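\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ntr}{\operatorname{tr}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Xf}{X_{\rm free}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\eps}{\varepsilon}

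\begin{document}

\title[Intrinsic freeness for non-self-adjoint matrices]{Intrinsic freeness
for the eigenvalues of non-self-adjoint random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of intrinsic freeness compares a Gaussian random matrix $X$ of
arbitrary mean and covariance with a deterministic operator $\Xf$. It
describes the eigenvalues of self-adjoint matrices and the singular values
of general ones. We extend it to the eigenvalues of non-self-adjoint
matrices. Our main result is a dimension-free bound on the distance between
the eigenvalue distribution of $X$ and the Brown measure of $\Xf$. It
involves the usual parameter $v(X)$ and a condition number $\kappa(X)$ for
the correlations between rows. The two measures are close when $v(X)$ is
small and $\log\kappa(X)\ll\log(1/v(X))$, and this range of $\kappa(X)$ is
optimal. We need no lower bound on the variances, no decay of correlations,
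and no estimate of a smallest singular value.

As a consequence, we obtain circular and elliptic laws for matrices that are
both sparse and dependent. We also show that, unlike in the self-adjoint
theory, the parameter $v(X)$ alone does not suffice: there are matrices with
$v(X)\lesssim d^{-1/4}$ whose free model is exactly circular, but half of
whose eigenvalues vanish.
\end{abstract}

\subjclass[2020]{60B20; 60E15; 46L54; 15B52}
\keywords{Random matrices; free probability; Brown measure; circular law;
capacity}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a $d\times d$ matrix $X$ whose entries are jointly Gaussian, with
no structure imposed on their means or covariances. Where do its eigenvalues
lie? For self-adjoint $X$ there is by now a satisfactory answer. Bandeira,
Boedihardjo and van Handel \cite{BBV23} attach to $X$ a deterministic
operator $\Xf$, in which the underlying Gaussian variables are replaced by
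free semicircular ones. They show that $X$ behaves like $\Xf$ as soon as
$$
 v(X):=\|\Cov(X)\|^{\frac12}
$$
is small, a phenomenon called \emph{intrinsic freeness}. The theory was
completed by Bandeira, Cipolloni, Schr\"oder and van Handel \cite{BCSV24},
who proved that with high probability the two spectra are close in Hausdorff
distance:
\begin{equation}\label{eq:bcsv}
 \mathrm{d_H}(\mathrm{sp}(X),\mathrm{sp}(\Xf))\lesssim
 v(X)^{\frac12}\,\|\EE(X-\EE X)^2\|^{\frac14}(\log d)^{\frac34}.
\end{equation}

When $X$ is not self-adjoint, these results describe its singular values,
but not its empirical eigenvalue distribution $\mu_X$. There is an obvious
candidate for the latter, the Brown measure $\mu_{\Xf}$ of the free model.
Both measures are determined by
\begin{equation}\label{eq:brown}
 \int\log|w-z|\,\mu_Y(dw)=\ntr\log|Y-z|,\qquad z\in\CC,
\end{equation}
where $\ntr$ is the normalized trace. The difficulty is the singularity of
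the logarithm. To see what can happen, let $X$ be a nilpotent Jordan block
to which a single Gaussian entry $e^{-cd}g$ has been added in the lower left
corner. Then $X^d=e^{-cd}g\id$, so the eigenvalues lie near the circle of
radius $e^{-c}$. The limiting singular value distribution of $X-z$ does not
depend on $c$. The location of the spectrum is thus decided by one
exponentially small singular value, far below the resolution of
\eqref{eq:bcsv}. Note, however, that the same computation applies to $\Xf$,
whose Brown measure lies near the same circle. The free model in the given
dimension knows the answer.

The classical approach to \eqref{eq:brown}, which led to the circular law
\cite{Gir84,Bai97,TV10}, is to prove that small singular values are
negligible; see the survey \cite{BC12}. This has been done for dense
variance profiles \cite{AEK18,CHNR18}, for band matrices and other sparse
profiles \cite{JJLO21,Tik23,Han25,Han26a}, and for polynomials of Ginibre
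and GUE matrices \cite{CGH22,Han26b,CKMYZ26}. Alt and Kr\"uger \cite{AK21}
treat correlated entries, assuming that the covariance is of mean-field type
and that correlations decay. One can also suppress small singular values by
adding a Ginibre matrix \cite{Sni02}, but in the above example this would
move all the eigenvalues.

The work closest to ours is the recent paper of Han and Song \cite{HS26},
who compare the log-determinant with a second moment. They obtain circular
and elliptic laws for doubly stochastic variance profiles whose largest
entry tends to zero arbitrarily slowly. For more general profiles they
obtain a comparison with the Brown measure in each dimension. Their models
are specified by a variance profile, and need not be Gaussian. Our aim is to
treat general dependence between the entries, which is the distinguishing
feature of \cite{BBV23,BCSV24}.

\subsection{Main results}

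One new parameter is needed. Let $\kappa(X)\in[1,\infty]$ be the smallest
constant such that
$$
 \Var(\xi_1)+\cdots+\Var(\xi_d)\le\kappa(X)\,\Var(\xi_1+\cdots+\xi_d)
$$
whenever $\xi_i$ is a linear function of the $i$th row of $X$. It measures
how nearly different rows can cancel each other. It does not depend on the
mean, it equals one if the rows are uncorrelated, and it cannot increase if
$X$ is multiplied entrywise by a deterministic matrix. The following is the
simplest form of our main result.

\begin{thm}\label{thm:intro}
Let $X$ be a Gaussian random matrix of any dimension, mean and covariance,
with $\EE\ntr X^*X\le1$ and $v(X)\le v\le\frac1{10}$. For every
$f\in C_c^2(\CC)$,
$$
 \EE\bigg|\int f\,d\mu_X-\int f\,d\mu_{\Xf}\bigg|\le
 C_f\,\frac{\log\kappa(X)+\log\log(1/v)}{\log(1/v)},
$$
where $C_f$ depends only on $f$.
\end{thm}

The proof gives more. We compare the determinants of $X-z$ and $\Xf-z$ for
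each fixed $z$, and that comparison is optimal up to the $\log\log$ term.
The upper bound on the determinant holds for all Gaussian matrices, with no
dependence on $\kappa(X)$. When the free model has few small singular
values, the rate becomes polynomial in $v$ and $\kappa(X)$ may be
exponentially large.

Nothing like $\kappa(X)$ appears in \eqref{eq:bcsv}, and one might expect
that it is not needed for well-behaved models. This is false even when $\Xf$
is a circular element, so that $\mu_{\Xf}$ is the uniform distribution on
the unit disc.

\begin{thm}\label{thm:counter}
For all integers $N,K\ge2$ there is a real centered Gaussian matrix $X$ of
dimension $d=KN+2N^2$ such that
$$
 \EE XX^*=\EE X^*X=\id,\qquad \EE X^2=0,\qquad v(X)^2\le\frac3N,
$$
and zero is an eigenvalue of $X$ of algebraic multiplicity at least $KN$.
\end{thm}

The first three identities imply that $\Xf$ is circular. For $K=2N$ we have
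$v(X)\le3d^{-1/4}$ and half of the eigenvalues vanish. For $K\gg N$ almost
all of them do. The dependence in this example is very mild: each Gaussian
variable appears in at most two entries.

\subsection{Scaling and capacity}

We do not show that small singular values are negligible, as in our
generality they are not. We use instead a symmetry of the determinant. If
$L,R$ are invertible matrices, the map $Y\mapsto LYR$ multiplies the
determinants of $X$ and $\Xf$ by the same factor, while it can change their
singular values completely. We therefore regularize the logarithm only after
a suitable scaling.

Two facts give the upper bound. First, every free model has a scaling in
which the noise has size $a$ and the regularization error is $O(1/a)$. The
matrices $L,R$ may be exponentially ill-conditioned, so $v(LXR)$ need not be
small. Second, moving $L,R$ slightly towards multiples of the identity
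restores intrinsic freeness, at a cost that is controlled by convexity.

For the lower bound, the scaling must depend on the realization of $X$.
Optimizing over scalings of the rows gives a capacity in the sense of
Gurvits \cite{Gur04,Gur08}. An inequality of van der Waerden type shows that
this capacity is not much larger than the determinant. This is the only step
in which $\kappa(X)$ appears. It remains to show that a scaling adapted to
$X$ does little better than a deterministic one, that is, to exchange an
infimum with an expectation. We do this by a parabolic maximum principle
(Proposition~\ref{prop:exchange}). The $d$ scaling parameters can react to
only $d$ directions of Gaussian space at a time, and these directions carry
a total normalized variance of at most $v(X)^2$.

Scaling was first used to study determinants of free models by Mai and
Speicher \cite{MS24}, who computed them in the centered case. Our use of
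conditional second moments goes back to Barvinok \cite{Bar99}, and second
moments are also the basis of \cite{HS26}. The counterexamples exploit the
gap between commutative and noncommutative rank, whose standard instance is
a skew-symmetric matrix of odd size \cite{Lov89,Gur04}.

\subsection{Organization of this paper}

Section~\ref{sec:main} states the results in full, and section~\ref{sec:appl}
gives applications. Intrinsic freeness for rescaled matrices is developed in
section~\ref{sec:scaled} and is used in section~\ref{sec:upper} to prove the
upper bound. The lower bound occupies sections~\ref{sec:cap}
and~\ref{sec:lower}. The remaining proofs, including the counterexamples,
are in section~\ref{sec:rest}.

\subsection{Notation}

We write $\tr$ for the trace on $\M_d(\CC)$ and $\ntr=\frac1d\tr$. The symbol
$\ntr$ also denotes the trace $\ntr\otimes\tau$ on
$\M_d(\CC)\otimes\mathcal A$, and we identify a matrix $M$ with
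$M\otimes\id$. We set $|Y|=(Y^*Y)^{1/2}$ and
$\|Y\|_p=(\EE\ntr|Y|^p)^{1/p}$, while $\|\cdot\|_\HS$ is the unnormalized
Hilbert--Schmidt norm. The projection on the $i$th coordinate is $E_i$. For a
complex random variable, $\Var(\xi)=\EE|\xi-\EE\xi|^2$. The letters $C,c$
denote positive universal constants that may change from line to line.

\section{Main results}\label{sec:main}

\subsection{The model and its parameters}

A Gaussian random matrix and its free model are given by
$$
 X=A_0+\sum_{k=1}^n g_kA_k,\qquad\quad
 \Xf=A_0\otimes\id+\sum_{k=1}^nA_k\otimes s_k.
$$
Here $A_0,\ldots,A_n\in\M_d(\CC)$ are arbitrary, $g_1,\ldots,g_n$ are
independent real standard Gaussians, and $s_1,\ldots,s_n$ are free standard
semicircular elements of a tracial $W^*$-probability space
$(\mathcal A,\tau)$; see \cite{NS06}. Note that $\|X\|_2=\|\Xf\|_2$. Writing
$A(y)=\sum_{k\ge1}y_kA_k$, we have
\begin{equation}\label{eq:v}
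 v(X)^2=\sup_{\|M\|_\HS\le1}\Var(\tr XM)
 =\sup_{y\in\CC^n,\,\|y\|\le1}\|A(y)\|_\HS^2.
\end{equation}

\begin{defn}
We denote by $\kappa(X)$ the smallest $\kappa\ge1$ such that
$$
 \sum_{i=1}^d\Var\big((XM)_{ii}\big)\le\kappa\,\Var(\tr XM)
 \qquad\text{for all }M\in\M_d(\CC),
$$
and set $\kappa(X)=\infty$ if there is none.
\end{defn}

This parameter refers to the rows in a given basis. All our results can of
course be applied in any other orthonormal basis, or to the columns.

The Fuglede--Kadison determinant is $\Delta(Y)=\exp(\ntr\log|Y|)$. It is
multiplicative, and equals $|\det Y|^{1/d}$ for $Y\in\M_d(\CC)$. The Brown
measure $\mu_Y$ is the unique probability measure that satisfies
\eqref{eq:brown}; see \cite{Bro86}. Thus
\begin{equation}\label{eq:girko}
 \int f\,d\mu_Y=\frac2\pi\int_\CC\partial\bar\partial f(z)\,
 \log\Delta(Y-z)\,dz\qquad\text{for }f\in C^2_c(\CC),
\end{equation}
where $dz$ is Lebesgue measure. Finally, we define
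$$
 \Psi(t):=\ntr\log(t^2+|\Xf|^2),\qquad\text{so that}\quad
 \Psi(0)=2\log\Delta(\Xf).
$$

\subsection{Determinants and eigenvalues}

All our positive results follow from the next theorem.

\begin{thm}\label{thm:main}
Let $X$ be a Gaussian random matrix with $\|X\|_2\le1$ and $\Delta(\Xf)>0$,
and let $0<v<1$ satisfy $v(X)\le v$. Set
$$
 \eta:=v^{\frac1{32}},\qquad\quad \omega:=\eta+\Psi(\eta)-\Psi(0).
$$
Then for every $0<\eps\le\frac12$,
\begin{align}
 \EE\big(\log\Delta(X)-\log\Delta(\Xf)\big)_+
 &\le C\eps+C\,\frac{\log(1/\eps)}{\log(1/v)}\,\omega,
 \label{eq:upper}\\
 \EE\big|\log\Delta(X)-\log\Delta(\Xf)\big|
 &\le C\eps+C\,\frac{\log(\kappa(X)/\eps)}{\log(1/v)}\,\omega.
 \label{eq:twosided}
\end{align}
\end{thm}

The quantity $\omega$ measures how much the singular values of $\Xf$ below
$\eta$ contribute to its determinant. It need not be small. The point of the
theorem is that $X$ reproduces this contribution up to a small relative
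error.

By Jensen's inequality $\Psi(\eta)\le\log2$, so that
$\omega\le2+2|\log\Delta(\Xf)|$. The choice $\eps=1/\log(1/v)$ gives the
following.

\begin{cor}\label{cor:det}
In the setting of Theorem~\ref{thm:main}, if $v\le\frac1{10}$ then
$$
 \EE\big|\log\Delta(X)-\log\Delta(\Xf)\big|\le
 C\,\frac{\log\kappa(X)+\log\log(1/v)}{\log(1/v)}\,
 \big(1+|\log\Delta(\Xf)|\big).
$$
\end{cor}

The last factor disappears when we integrate over a spectral parameter.

\begin{cor}\label{cor:potential}
If $\|X\|_2\le1$ and $v(X)\le v\le\frac1{10}$, then for every $r>0$
$$
 \EE\int_{|z|\le r}\big|\log\Delta(X-z)-\log\Delta(\Xf-z)\big|\,dz\le
 C_r\,\frac{\log\kappa(X)+\log\log(1/v)}{\log(1/v)},
$$
where $C_r$ depends only on $r$. If the absolute value is replaced by the
positive part, the term $\log\kappa(X)$ can be omitted.
\end{cor}

\begin{proof}
For $|z|\le r$ we have $\|X-z\|_2\le1+r$, and so
$\log\Delta(\Xf-z)\le\log(1+r)$. By \eqref{eq:brown} and Fubini's theorem,
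$\int_{|z|\le r}\log\Delta(\Xf-z)\,dz\ge\int_{|z|\le1}\log|z|\,dz=-\frac\pi2$.
Hence $\int_{|z|\le r}|\log\Delta(\Xf-z)|\,dz\le C_r$. Now apply
Corollary~\ref{cor:det} to $(X-z)/(1+r)$ and integrate. The last claim
follows in the same way from \eqref{eq:upper}.
\end{proof}

Theorem~\ref{thm:intro} follows from Corollary~\ref{cor:potential} and
\eqref{eq:girko}.

\subsection{Optimality}

Neither the logarithmic rate nor the dependence on $\kappa(X)$ can be
improved in general.

\begin{prop}\label{prop:sharp}
For all $0<v\le\frac1{10}$ and $\kappa\ge1$ there is a Gaussian matrix $X$
with $\|X\|_2\le1$, $v(X)\le v$, $\kappa(X)\le\kappa$ and
$|\log\Delta(\Xf)|\le2$, such that
$$
 \EE\big|\log\Delta(X)-\log\Delta(\Xf)\big|\ge
 c\,\frac{1+\log\kappa}{\log(1/v)}.
$$
Moreover, let $v\to0$ with $\kappa=v^{-\delta}$ for a fixed $\delta>0$. Then
$\mu_{\Xf}$ concentrates on the circle $|z|=e^{-1}$, while with probability
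$1-o(1)$ at least a third of the eigenvalues of $X$ have modulus at most
$e^{-1-\delta/7}+o(1)$.
\end{prop}

\begin{rem}
We do not know whether the term $\log\log(1/v)$ is needed. We have made no
attempt to optimize the exponent $\frac1{32}$, and we do not treat
non-Gaussian matrices. Models with repeated entries, such as the
linearizations of general polynomials \cite{Han26b,CKMYZ26}, typically have
$\kappa(X)=\infty$, so that only our upper bound applies to them.
Theorem~\ref{thm:counter} shows that a lower bound for such models must use
more of their structure. It would be interesting to know whether the
circular law can fail in the setting of that theorem when
$v(X)\ll d^{-1/4}$.
\end{rem}

\section{Applications}\label{sec:appl}

\subsection{Circular and elliptic laws}

For $-1<\varrho<1$, let $\nu_\varrho$ be the uniform distribution on the
filled ellipse centered at zero with real and imaginary semiaxes $1+\varrho$
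and $1-\varrho$. Thus $\nu_0$ is the circular law.

\begin{thm}\label{thm:elliptic}
Let $X$ be a centered Gaussian matrix with
$$
 \EE XX^*=\EE X^*X=\id,\qquad \EE X^2=\varrho\id,\qquad
 v(X)\le v\le\tfrac1{10}.
$$
Then for every $f\in C^2_c(\CC)$ supported in $\{|z|\le r\}$,
$$
 \EE\bigg|\int f\,d\mu_X-\int f\,d\nu_\varrho\bigg|\le
 C_r\,\|\partial\bar\partial f\|_{L^1}\,v^{\frac1{32}}\,(1+\log\kappa(X)).
$$
\end{thm}

The proof is in section~\ref{sec:pfelliptic}. The theorem allows any
sparsity pattern and correlations of any range, and it applies when
$\kappa(X)$ is as large as $\exp(v^{-1/33})$. As
$\|\partial\bar\partial f\|_{L^1}$ is invariant under dilation, it also
gives information on scales that are a small power of $v$.

\begin{example}[Long products]
Let $X_1,\ldots,X_K$ be complex Ginibre matrices of size $N$ with entries of
variance $\frac1N$, whose joint law is Gaussian and circularly symmetric.
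Suppose the covariance matrix of all $KN^2$ entries has its spectrum in
$[\frac1{\Lambda N},\frac\Lambda N]$. This holds, for example, for a
stationary autoregressive sequence. The block cyclic matrix $X$ with $X_t$
in position $(t,t+1)$ satisfies the hypotheses of Theorem~\ref{thm:elliptic}
with $\varrho=0$, $v(X)^2\le\Lambda/N$ and $\kappa(X)\le\Lambda^2$. Its
eigenvalues are the $K$th roots of the eigenvalues $\lambda_i$ of
$X_1\cdots X_K$. Thus for fixed $\Lambda$ and $N\to\infty$, the empirical
distribution of $|\lambda_i|^{1/K}$ converges in probability to the density
$2x\,1_{[0,1]}(x)$, uniformly in the length $K$ of the product.
\end{example}

\subsection{Structured perturbations of arbitrary matrices}

Let $A,B\in\M_d(\CC)$ be deterministic, let $Z$ be a centered Gaussian
matrix with $\Lambda^{-1}\id\le\Cov(Z)\le\id$, and set
$$
 X_{ij}=A_{ij}+B_{ij}Z_{ij}.
$$
For any matrix $M$, both $\sum_i\Var((XM)_{ii})$ and $\Var(\tr XM)$ lie
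between $\Lambda^{-1}$ and $1$ times $\sum_{i,j}|B_{ij}M_{ji}|^2$. Hence
$\kappa(X)\le\Lambda$ and $v(X)\le\max_{i,j}|B_{ij}|$, and
Theorem~\ref{thm:intro} yields the following.

\begin{cor}
Consider a sequence of such models for which $\|A\|_2$, $\|B\|_2$ and
$\Lambda$ are bounded and $\max_{i,j}|B_{ij}|\to0$. Then
$\int f\,d\mu_X-\int f\,d\mu_{\Xf}\to0$ in probability for every
$f\in C_c(\CC)$.
\end{cor}

Here $Z$ may be a stationary Gaussian field on $\mathbb Z^2$ whose spectral
density is bounded above and below. It may also be a GUE matrix, whose
entries are uncorrelated as complex random variables. The corollary thus
covers complex Hermitian noise with any variance profile added to any
non-normal matrix. No assumption is made on the pseudospectrum of $A$.

\subsection{Determinants of centered matrices}

When $\EE X=0$, Mai and Speicher \cite[Theorem 1.2]{MS24} proved that
$$
 2\log\Delta(\Xf)=\inf_{M>0}\big\{\ntr\log\EE[XMX^*]-\ntr\log M\big\}-1.
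$$
By Corollary~\ref{cor:det}, this variational formula also gives the typical
value of $\frac1d\log|\det X|^2$ for Gaussian matrices with dependent
entries. It plays the role for determinants that Lehner's formula plays for
spectral edges in \cite{BCSV24}.

\section{Rescaled determinants}\label{sec:scaled}

In sections \ref{sec:scaled}--\ref{sec:lower} we fix $X,v,\eta,\omega$ as in
Theorem~\ref{thm:main} and write $G=X-\EE X$. Thus $\|G\|_2\le1$ and
$v(X)\le\eta^{32}$. For invertible $L,R\in\M_d(\CC)$ define
\begin{align*}
 \varphi(Y)&:=\ntr\log(\id+Y^*Y),\\
 \ell(Y;L,R)&:=\varphi(LYR)-2\log\Delta(L)-2\log\Delta(R).
\end{align*}
Then
\begin{equation}\label{eq:ellbasic}
 \ell(Y;L,R)\ge2\log\Delta(Y),\qquad
 \ell(Y;t^{-1}\id,\id)=\ntr\log(t^2+|Y|^2).
\end{equation}
We call a pair $(L,R)$ of deterministic positive definite matrices
\emph{$a$-admissible} if $\|LGR\|_2\le a$. For $1\le a\le\eta^{-4}$ we always
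set
\begin{equation}\label{eq:gamma}
 \gamma:=\frac{\log a}{8\log(1/\eta)}\in[0,\tfrac12],\qquad
 \text{so that}\quad\eta^{8\gamma}=\frac1a.
\end{equation}
This section proves that the determinant of either model is controlled by
the regularized determinant of the other, in any admissible scaling.

\begin{prop}\label{prop:scaled}
Let $1\le a\le\eta^{-4}$ and let $(L,R)$ be $a$-admissible. Then
\begin{gather}
 \Psi(0)\le(1-\gamma)\,\EE\ell(X;L,R)+\gamma\Psi(\eta)+\frac Ca,
 \label{eq:scaled1}\\
 \EE\big(2\log\Delta(X)-(1-\gamma)\,\ell(\Xf;L,R)-\gamma\Psi(\eta)\big)_+
 \le\frac Ca.\label{eq:scaled2}
\end{gather}
\end{prop}

\subsection{Two lemmas}

The derivative of $\varphi$ in the direction $B$ is
$2\,\mathrm{Re}\ntr[(\id+Y^*Y)^{-1}Y^*B]$, and
$\|(\id+Y^*Y)^{-1}Y^*\|\le\frac12$. Therefore
\begin{equation}\label{eq:lip}
 |\varphi(Y)-\varphi(Y')|\le\ntr|Y-Y'|.
\end{equation}
The only input we need from the self-adjoint theory is
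\cite[Theorem 2.8]{BBV23}. It implies that for any self-adjoint Gaussian
matrix $S$ and $t>0$,
\begin{equation}\label{eq:bbv}
 \big|\EE\ntr(it-S)^{-1}-\ntr(it-S_{\rm free})^{-1}\big|\le
 Ct^{-5}\,v(S)^2\,\|\EE(S-\EE S)^2\|.
\end{equation}

\begin{lem}\label{lem:smooth}
Let $Y$ be a Gaussian matrix and $b\ge\max\{1,\|Y-\EE Y\|_2\}$. Then
$$
 \EE|\varphi(Y)-\varphi(Y_{\rm free})|\le C\,(b^2v(Y))^{\frac23}.
$$
\end{lem}

\begin{proof}
By \eqref{eq:v} and \eqref{eq:lip}, $\varphi(Y)$ is a Lipschitz function of
the Gaussian variables with constant
$\min\{v(Y),b\}\le(b^2v(Y))^{2/3}$. By the Poincar\'e inequality, it suffices
to bound $|\EE\varphi(Y)-\varphi(Y_{\rm free})|$.

Let $Z=Y-\EE Y$ and $m>0$. Let $p$ and $q$ be the spectral projections of
$\EE ZZ^*$ and $\EE Z^*Z$ for the interval $[0,m^2]$. Both $\ntr(\id-p)$ and
$\ntr(\id-q)$ are at most $b^2/m^2$. Writing
$Z-pZq=(\id-p)Z+pZ(\id-q)$, we obtain $\|Z-pZq\|_1\le2b^2/m$ by
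Cauchy--Schwarz, and the same holds for the free model. By \eqref{eq:lip},
we may replace $Y$ by $Y'=\EE Y+pZq$ at a cost of $4b^2/m$.

The dilation $S=\big[\begin{smallmatrix}0&Y'\\Y'^*&0\end{smallmatrix}\big]$
satisfies $v(S)^2\le2v(Y)^2$ and $\|\EE(S-\EE S)^2\|\le m^2$, and
$\varphi(Y')=\ntr\log(\id+S^2)$. Since
$$
 \log(1+x^2)=2\int_1^\infty\Big(\frac1t+\mathrm{Im}\frac1{it-x}\Big)\,dt,
$$
\eqref{eq:bbv} gives $|\EE\varphi(Y')-\varphi(Y'_{\rm free})|\le Cv(Y)^2m^2$.
Choose $m=(b/v(Y))^{2/3}$.
\end{proof}

Applying the lemma to $Y=X/\eta$, we obtain in particular
\begin{equation}\label{eq:anchor}
 \EE\ntr\log(\eta^2+|X|^2)\le\Psi(\eta)+C\eta^4.
\end{equation}

\begin{lem}\label{lem:convex}
Let $L,R>0$, and set $L_t=\eta^{-t}L^{1-t}$ and $R_t=R^{1-t}$. If
$Y\in\M_d(\CC)$ or $Y=\Xf$, then $t\mapsto\ell(Y;L_t,R_t)$ is convex.
\end{lem}

\begin{proof}
The terms $\log\Delta(L_t)$ and $\log\Delta(R_t)$ are affine in $t$. Let $Y$
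be a matrix, written in an eigenbasis of $L$ on the left and of $R$ on the
right. By the Cauchy--Binet formula, $\det(\id+|L_tYR_t|^2)$ is the sum of
the squared moduli of all minors of $L_tYR_t$. Each term has the form
$\alpha e^{\beta t}$ with $\alpha\ge0$, so the logarithm of the sum is
convex.

For $\Xf$, apply this to $A_0\otimes\id+\sum_kA_k\otimes G_k^N$, where $G_k^N$
are independent normalized GUE matrices. Then take expectations and let
$N\to\infty$, using asymptotic freeness \cite{NS06}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:scaled}}

By \eqref{eq:ellbasic} and Lemma~\ref{lem:convex},
$$
 2\log\Delta(Y)\le\ell(Y;L_\gamma,R_\gamma)\le
 (1-\gamma)\,\ell(Y;L,R)+\gamma\ntr\log(\eta^2+|Y|^2)
$$
both for $Y=X$ and for $Y=\Xf$. In view of \eqref{eq:anchor}, both claims
follow once we show
\begin{equation}\label{eq:shrunk}
 \EE\big|\varphi(L_\gamma XR_\gamma)-\varphi(L_\gamma\Xf R_\gamma)\big|
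 \le\frac Ca.
\end{equation}

Use again eigenbases of $L$ and $R$, and let $\rho_{ij}$ be the product of
the $i$th eigenvalue of $L$ and the $j$th eigenvalue of $R$. The entries of
$LGR$ are $\rho_{ij}G_{ij}$, and those of $L_\gamma GR_\gamma$ are
$m_{ij}G_{ij}$, where
$$
 m_{ij}=\eta^{-1}(\eta\rho_{ij})^{1-\gamma}
 =\rho_{ij}(\eta\rho_{ij})^{-\gamma}\le\max\{\rho_{ij},\eta^{-1}\}.
$$
Split $L_\gamma GR_\gamma=G'+G''$, where $G'$ contains the entries with
$\eta\rho_{ij}\le\eta^{-16}$.

For the entries of $G''$ we have $m_{ij}\le a^{-2}\rho_{ij}$ by
\eqref{eq:gamma}. Thus $\|G''_{\rm free}\|_2=\|G''\|_2\le1/a$, and by
\eqref{eq:lip} we may delete $G''$ from both models at a cost of $2/a$. For
the entries of $G'$ we have $m_{ij}\le\eta^{-17}$, so $v(G')\le\eta^{15}$ by
\eqref{eq:v}. Moreover, $\|G'\|_2^2\le a^2+\eta^{-2}\le2\eta^{-8}$.
Lemma~\ref{lem:smooth}, applied to $L_\gamma A_0R_\gamma+G'$, bounds the
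remaining error by $C\eta^{14/3}\le C/a$. This proves \eqref{eq:shrunk}.
\qed

\section{The upper bound}\label{sec:upper}

A free model may have many small singular values. We now show that they can
always be scaled away.

\begin{prop}\label{prop:wegner}
For every $a>0$ there is an $a$-admissible pair $(L,R)$ with
$$
 \ell(\Xf;L,R)\le\Psi(0)+\frac{12}a.
$$
\end{prop}

\subsection{Proof of Proposition \ref{prop:wegner}}

Freeness enters through the following consequence of the matrix Dyson
equation.

\begin{lem}\label{lem:dyson}
Let $Y=B_0\otimes\id+\sum_{k\ge1}B_k\otimes s_k$, and define
$$
 \alpha=(\mathrm{id}\otimes\tau)[(\id+YY^*)^{-1}],\qquad
 \beta=(\mathrm{id}\otimes\tau)[(\id+Y^*Y)^{-1}].
$$
Then $\sum_{k\ge1}\ntr[\alpha B_k\beta B_k^*]\le1$.
\end{lem}

\begin{proof}
Write $\breve B=\big[\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\big]$
and $T=(\mathrm{id}\otimes\tau)[(i-\breve Y)^{-1}]$, so that
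$-\mathrm{Im}\,T=\alpha\oplus\beta$. The Dyson equation \cite{HT05} states
that $T^{-1}=i-\breve B_0-\sum_{k\ge1}\breve B_kT\breve B_k$. Hence
$$
 V:=\mathrm{Im}(T^{-1})=\id+
 \Big(\sum_{k\ge1}B_k\beta B_k^*\Big)\oplus
 \Big(\sum_{k\ge1}B_k^*\alpha B_k\Big).
$$
We can write $T^{-1}=V^{1/2}(S+i)V^{1/2}$ with $S$ self-adjoint, which gives
$-\mathrm{Im}\,T=V^{-1/2}(\id+S^2)^{-1}V^{-1/2}\le V^{-1}$. Thus
$\alpha\le(\id+\sum_kB_k\beta B_k^*)^{-1}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wegner}]
For $\theta>0$ and invertible $L,R$, let
$$
 J_\theta(L,R)=\ell(\Xf;L,R)+\theta\|LGR\|_2^2,\qquad
 j(\theta)=\inf_{L,R}J_\theta(L,R).
$$
By \eqref{eq:ellbasic}, $\Psi(0)\le j(\theta)\le\Psi(t)+\theta t^{-2}$ for
all $t>0$. Thus $j(\theta)\to\Psi(0)$ as $\theta\downarrow0$. We claim that
\begin{equation}\label{eq:doubling}
 j(2\theta)\le j(\theta)+\theta^{\frac13}.
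\end{equation}

For $\delta>0$, let $(L,R)$ minimize the proper function
$$
 J_\theta(L,R)+\delta\log\big(\|L\|_\HS^2+\|L^{-1}\|_\HS^2+
 \|R\|_\HS^2+\|R^{-1}\|_\HS^2\big).
$$
Then $J_\theta(L,R)\to j(\theta)$ as $\delta\downarrow0$. Let $B_k=LA_kR$ and
define $\alpha,\beta$ as in Lemma~\ref{lem:dyson}. For self-adjoint $S$, the
derivative of $J_\theta(e^{tS}L,R)$ at $t=0$ is
$2\ntr[S(\theta\sum_{k\ge1}B_kB_k^*-\alpha)]$, while that of the added term
is at most $2\delta\|S\|$ in modulus. Arguing in the same way for $R$, we get
$$
 \theta\sum_{k\ge1}B_kB_k^*=\alpha+o(1),\qquad
 \theta\sum_{k\ge1}B_k^*B_k=\beta+o(1)\qquad\text{as }\delta\downarrow0.
$$
In particular, $\alpha,\beta,B_1,\ldots,B_n$ stay bounded. Pass to a limit
along a subsequence, keeping the same notation. The limit satisfies these
identities exactly, as well as the conclusion of Lemma~\ref{lem:dyson}.

Let $(u_i)$ and $(w_j)$ be orthonormal eigenbases of $\alpha$ and $\beta$,
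with eigenvalues $\alpha_i$ and $\beta_j$, and set
$m_{ij}=\frac\theta d\sum_{k\ge1}|\langle u_i,B_kw_j\rangle|^2$. Then
$$
 \sum_jm_{ij}=\frac{\alpha_i}d,\qquad\sum_im_{ij}=\frac{\beta_j}d,\qquad
 \sum_{i,j}m_{ij}\alpha_i\beta_j\le\theta.
$$
H\"older's inequality, with sums over the pairs with $m_{ij}>0$, yields
$$
 \sum m_{ij}\le\Big(\sum m_{ij}\alpha_i\beta_j\Big)^{\frac13}
 \Big(\sum\frac{m_{ij}}{\alpha_i}\Big)^{\frac13}
 \Big(\sum\frac{m_{ij}}{\beta_j}\Big)^{\frac13}\le\theta^{\frac13}.
$$
The left-hand side is the limit of $J_{2\theta}(L,R)-J_\theta(L,R)$, which
proves \eqref{eq:doubling}.

Summing \eqref{eq:doubling} over dyadic scales gives
$j(\theta)\le\Psi(0)+4\theta^{1/3}$. Choose $L,R$ with
$J_\theta(L,R)\le\Psi(0)+5\theta^{1/3}$. By polar decomposition they may be
taken positive definite. As $\ell(\Xf;L,R)\ge\Psi(0)$, we have
$\|LGR\|_2^2\le5\theta^{-2/3}$. It remains to choose
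$\theta^{1/3}=\sqrt5/a$.
\end{proof}

\subsection{Proof of \texorpdfstring{\eqref{eq:upper}}{the upper bound}}

Proposition~\ref{prop:wegner} and \eqref{eq:scaled2} give
$$
 \EE\big(2\log\Delta(X)-\Psi(0)\big)_+\le\frac Ca+\gamma\omega
 \qquad\text{for }1\le a\le\eta^{-4}.
$$
If $\eps\ge\eta^4$, choose $a=1/\eps$. Otherwise choose $a=\eta^{-4}$. The
right-hand side is then at most $C\omega$, which suffices because
$\log(1/\eps)\ge\frac18\log(1/v)$ in this case. \qed

\section{Capacity}\label{sec:cap}

For $Y\in\M_d(\CC)$ and a tuple $S=(S_1,\ldots,S_d)$ of positive semidefinite
matrices, define
$$
 F(Y,S):=\inf_{h\in\RR^d}\frac1d\bigg\{
 \log\det\bigg(\sum_{i=1}^de^{h_i}(Y^*E_iY+S_i)\bigg)-\sum_{i=1}^dh_i\bigg\}.
$$
This is the normalized logarithm of a capacity as in \cite{Gur08}. It is
increasing in $S$, and $F(Y,0)=2\log\Delta(Y)$. We will use two more
properties. First, the polynomial $\det(\sum_jz_jB_j)$ has nonnegative
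coefficients when all $B_j\ge0$, so its logarithm is convex in the variables
$\log z_j$. Partial minimization preserves convexity, and so
\begin{equation}\label{eq:Fconvex}
 (s,t)\mapsto F(Y,e^sS+e^tS')\quad\text{is convex}.
\end{equation}
Second, choosing $h=0$ and using the concavity of $\log\det$,
\begin{equation}\label{eq:Fanchor}
 F(Y,S)\le\ntr\log(\eta^2+|Y|^2)+\eta^{-2}\sum_i\ntr S_i.
\end{equation}

Let $\Sigma_i=\sum_{k\ge1}A_k^*E_iA_k$ be the covariance of the $i$th row of
$X$. The goal of this section is the following bound, which does not involve
$\kappa(X)$.

\begin{thm}\label{thm:cap}
For every $a\ge1$,
$$
 \EE F\big(X,\tfrac2a\Sigma\big)\ge
 \Psi(0)-\frac Ca-C\,\frac{\log a}{\log(1/v)}\,\omega.
$$
\end{thm}

\subsection{Exchanging the infimum and the expectation}

The minimizing $h$ in the definition of $F(X,S)$ is random, while
Proposition~\ref{prop:scaled} concerns deterministic scalings. We will
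compensate for this by adding variance in a few directions. Let
$\mathcal B$ be the compact convex set of real symmetric $n\times n$
matrices $\Gamma$ with $0\le\Gamma\le\id$ and $\tr\Gamma\le d$, and let
$\Sigma_i^\Gamma=\sum_{k,l\ge1}\Gamma_{kl}A_k^*E_iA_l$. Diagonalizing
$\Gamma$ and using \eqref{eq:v} shows that
\begin{equation}\label{eq:boost}
 0\le\Sigma_i^\Gamma\le\Sigma_i,\qquad
 \sum_i\ntr\Sigma_i^\Gamma\le v^2\qquad\text{for }\Gamma\in\mathcal B.
\end{equation}

\begin{prop}\label{prop:exchange}
For $a>0$, let $I(a)$ be the infimum of $\EE\ell(X;L,R)$ over all
$a$-admissible pairs. Then
$$
 I(a)\le\EE\sup_{\Gamma\in\mathcal B}F(X,a^{-2}\Sigma+a\Sigma^\Gamma)
 +\frac2a.
$$
\end{prop}

To prepare for the proof, fix $\delta>0$. For $x\in\RR^n$, $h\in\RR^d$ and
$\Gamma\in\mathcal B$, write $X(x)=A_0+A(x)$ and
$D=\diag(e^{h_1},\ldots,e^{h_d})$, and define
\begin{gather*}
 W=\delta\id+\sum_ie^{h_i}(a^{-2}\Sigma_i+a\Sigma_i^\Gamma),\qquad
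 M=X(x)^*DX(x)+W,\\
 f(x,h,\Gamma)=\log\det M-\sum_ih_i+\delta\|h\|^2.
\end{gather*}
Let $Q=Q(x,h,\Gamma)\ge0$ be the real symmetric $n\times n$ matrix with
$$
 \langle y,Qy\rangle=\tr[M^{-1}A(y)^*DA(y)],\qquad y\in\RR^n.
$$
Then $\tr[\Gamma'Q]=\tr[M^{-1}\sum_ie^{h_i}\Sigma_i^{\Gamma'}]$ for every
symmetric $\Gamma'$, and therefore
\begin{equation}\label{eq:Q}
 \nabla_\Gamma f=aQ,\qquad\quad\tr[\Gamma Q]\le\frac da.
\end{equation}

\begin{lem}\label{lem:mixed}
We have $\nabla_h^2f\ge2\delta\id$, and for all $u\in\RR^d$ and $y\in\RR^n$
$$
 \langle u,(\nabla_h\nabla_xf)\,y\rangle^2\le
 4\,\langle u,(\nabla_h^2f)\,u\rangle\,\langle y,Qy\rangle.
$$
\end{lem}

\begin{proof}
Write $a^{-2}\id+a\Gamma=\sum_jy_jy_j^*$ with $y_j\in\RR^n$. Then $M=Z^*Z$,
where $Z$ is obtained by stacking the blocks $D^{1/2}X(x)$, $D^{1/2}A(y_j)$
and $\delta^{1/2}\id$. Let $P=ZM^{-1}Z^*$ be the projection on the range of
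$Z$, and let $P^\perp=\id-P$.

Replacing $h$ by $h+tu$ replaces $M$ by $Z^*e^{tU}Z$, where
$U=\diag(u)\oplus\cdots\oplus\diag(u)\oplus0$. The first two derivatives of
$\log\det M$ in the direction $u$ are therefore
$$
 \tr[UP]\qquad\text{and}\qquad
 \tr[U^2P]-\tr[UPUP]=\|P^\perp UP\|_\HS^2.
$$
This proves the first claim.

Let $\dot Z$ be the derivative of $Z$ with respect to $x$ in the direction
$y$. Its only nonzero block is $D^{1/2}A(y)$. The corresponding derivative
of $P$ is $T+T^*$, where $T=P^\perp\dot ZM^{-1}Z^*$. We have $T=P^\perp TP$
and $\|T\|_\HS^2\le\tr[\dot ZM^{-1}\dot Z^*]=\langle y,Qy\rangle$. The mixed
derivative equals $2\,\mathrm{Re}\tr[PUP^\perp T]$, so the second claim
follows from Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exchange}]
For $s\in[0,1]$ define
$$
 \bar f(s,x,h,\Gamma)=\EE f(x+\sqrt s\,g,h,\Gamma),\qquad
 \Theta(s,x,\Gamma)=\min_h\bar f(s,x,h,\Gamma),
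$$
and let $\bar Q$ be the corresponding average of $Q$. Since $M\ge\delta\id$,
all derivatives of $f$ grow at most polynomially in $x$, locally uniformly
in $(h,\Gamma)$. We may thus differentiate under the expectation. As
$\bar f$ is strongly convex in $h$, the minimizer is unique. The function
$\Theta$ is continuous, and it is smooth for $s>0$ by the implicit function
theorem. It is bounded below and grows at most linearly in $\|x\|$.

\medskip
\textbf{Step 1.} Let $\mathcal L=\partial_s-\frac12\sum_k\partial_{x_k}^2$.
We claim that for $s>0$,
\begin{equation}\label{eq:subsol}
 \mathcal L\Theta(s,x,\Gamma)\le\frac{2d}a\qquad
 \text{whenever $\Gamma$ maximizes $\Theta(s,x,\cdot)$ on $\mathcal B$.}
\end{equation}
Set $\mathsf H=\nabla_h^2\bar f$ and $\mathsf J=\nabla_h\nabla_x\bar f$, and
let $\mathsf R=\mathsf J^*\mathsf H^{-1}\mathsf J$. Here and below,
everything is evaluated at the minimizing $h$. Implicit differentiation
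gives $\partial_s\Theta=\partial_s\bar f$ and
$\nabla_x^2\Theta=\nabla_x^2\bar f-\mathsf R$. As $\mathcal L\bar f=0$, we
obtain $\mathcal L\Theta=\frac12\tr\mathsf R$.

By Cauchy--Schwarz, Lemma~\ref{lem:mixed} remains valid for $\bar f$ and
$\bar Q$, which means that $\mathsf R\le4\bar Q$. The matrix $\mathsf R$ has
rank at most $d$, so the projection $\Gamma'$ on its range belongs to
$\mathcal B$. By \eqref{eq:Q} we have $\nabla_\Gamma\Theta=a\bar Q$, so the
maximality of $\Gamma$ implies $\tr[(\Gamma'-\Gamma)\bar Q]\le0$. Thus
$$
 \tr\mathsf R=\tr[\Gamma'\mathsf R]\le4\tr[\Gamma'\bar Q]
 \le4\tr[\Gamma\bar Q]\le\frac{4d}a,
$$
which proves \eqref{eq:subsol}.

\medskip
\textbf{Step 2.} Let
$w(s,x)=\EE\max_{\Gamma}\Theta(0,x+\sqrt s\,g,\Gamma)$, so that
$\mathcal Lw=0$ for $s>0$. For $\xi>0$, the function
$$
 \Xi(s,x,\Gamma)=\Theta(s,x,\Gamma)-w(s,x)-\frac{2ds}a
 -\xi\big(\|x\|^2+(n+1)s\big)
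$$
attains its maximum on $[0,1]\times\RR^n\times\mathcal B$. At a maximizer
with $s>0$ we would have $\mathcal L\Xi\ge0$, whereas \eqref{eq:subsol} gives
$\mathcal L\Xi\le-\xi$. The maximum is therefore attained at $s=0$, where
$\Xi\le0$. Evaluating at $(1,0,0)$ and letting $\xi\downarrow0$ yields
\begin{equation}\label{eq:maxprinciple}
 \min_h\EE f(g,h,0)\le\EE\max_{\Gamma\in\mathcal B}\min_hf(g,h,\Gamma)
 +\frac{2d}a.
\end{equation}

\medskip
\textbf{Step 3.} For $\Gamma=0$ and any $h$, the pair $L=D^{1/2}$,
$R=W^{-1/2}$ is $a$-admissible, because
$\|LGR\|_2^2=\ntr[W^{-1}\sum_ie^{h_i}\Sigma_i]\le a^2$. Moreover,
$f(g,h,0)=d\,\ell(X;L,R)+\delta\|h\|^2$. The left-hand side of
\eqref{eq:maxprinciple} is thus at least $d\,I(a)$.

As $\delta\downarrow0$, the continuous functions
$\Gamma\mapsto\min_hf(g,h,\Gamma)$ decrease to
$d\,F(X,a^{-2}\Sigma+a\Sigma^\Gamma)$. As $\mathcal B$ is compact, their
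maxima decrease to the supremum of the limit. We conclude by monotone
convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cap}}

Write $\Phi(a)=\EE F(X,\frac2a\Sigma)$.

Suppose first that $a\le\eta^{-4}$, and let $\gamma$ be as in
\eqref{eq:gamma}. The geometric mean of $(a^{-1},a^{-1})$ and
$(\eta^8,\eta^{-16})$ with weights $1-\gamma$ and $\gamma$ is
$(a^{\gamma-2},a^{\gamma+1})$, which dominates $(a^{-2},a)$. By monotonicity
and \eqref{eq:Fconvex}--\eqref{eq:boost}, every $\Gamma\in\mathcal B$
satisfies
\begin{align*}
 F(X,a^{-2}\Sigma+a\Sigma^\Gamma)
 &\le(1-\gamma)F(X,a^{-1}\Sigma+a^{-1}\Sigma^\Gamma)
 +\gamma F(X,\eta^8\Sigma+\eta^{-16}\Sigma^\Gamma)\\
 &\le(1-\gamma)F(X,\tfrac2a\Sigma)+\gamma\ntr\log(\eta^2+|X|^2)+\eta^4.
\end{align*}
Proposition~\ref{prop:exchange} and \eqref{eq:anchor} give the first of the
following inequalities, and \eqref{eq:scaled1} gives the second:
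\begin{align*}
 I(a)&\le(1-\gamma)\Phi(a)+\gamma\Psi(\eta)+C/a,\\
 \Psi(0)&\le(1-\gamma)I(a)+\gamma\Psi(\eta)+C/a.
\end{align*}
Thus $(1-\gamma)^2(\Psi(0)-\Phi(a))\le2\gamma\omega+C/a$. As
$\gamma\le\frac12$, this proves the theorem for $a\le\eta^{-4}$.

In particular, $\Phi(\eta^{-4})\ge\Psi(0)-C\omega$. On the other hand,
$\Phi(\eta^{-3})\le\Psi(0)+C\omega$ by \eqref{eq:Fanchor} and
\eqref{eq:anchor}. By \eqref{eq:Fconvex}, $\Phi(a)$ is a convex function of
$\log a$. For $a>\eta^{-4}$ we therefore have
$$
 \Phi(a)\ge\Phi(\eta^{-4})-\frac{\log(a\eta^4)}{\log(1/\eta)}
 \big(\Phi(\eta^{-3})-\Phi(\eta^{-4})\big)
 \ge\Psi(0)-C\,\frac{\log a}{\log(1/v)}\,\omega,
$$
which completes the proof. \qed

\section{The lower bound}\label{sec:lower}

It remains to pass from the capacity to the determinant. We assume that
$\kappa:=\kappa(X)$ is finite, as otherwise there is nothing to prove.

\begin{prop}\label{prop:quenched}
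For every $\eps>0$,
$$
 2\,\EE\log\Delta(X)\ge\EE F(X,\eps^5\kappa^{-1}\Sigma)-5\eps.
$$
\end{prop}

The proof uses the auxiliary matrix
$$
 H=\sum_{i=1}^d\sum_{k=1}^n\zeta_{ik}E_iA_k,
$$
where $\zeta_{ik}$ are independent standard complex Gaussians, independent
of $X$. Its rows are independent, and $\EE H^*E_iH=\Sigma_i$. We will use
that if $p$ is a holomorphic polynomial with values in a Hilbert space and
$\zeta$ is a circularly symmetric Gaussian vector, then
\begin{equation}\label{eq:psh}
 \log\|p(0)\|\le\EE\log\|p(\zeta)\|.
\end{equation}
This holds because $w\mapsto\log\|p(w\zeta)\|$ is subharmonic on $\CC$.

\subsection{A van der Waerden inequality}

The next lemma is proved by the induction of Gurvits \cite{Gur08}; see
\cite{AO17} for related inequalities. The classical bound loses a factor
$e^{-d}$, which we cannot afford. By giving the mean and the covariance
separate variables, we reduce the loss to $e^{-\lambda d}$.

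\begin{lem}\label{lem:vdw}
For $Y\in\M_d(\CC)$ and $t,\lambda>0$,
$$
 \tfrac1d\log\EE|\det(Y+tH)|^2\ge F(Y,\lambda t^2\Sigma)-\lambda.
$$
\end{lem}

\begin{proof}
Call a polynomial \emph{stable} if it is identically zero, or does not vanish
when all its variables lie in the open upper half plane. We recall from
\cite[\S2]{Wag11} that $\det(\sum_jz_jB_j)$ is stable if all $B_j\ge0$, and
that stability is preserved by partial differentiation and by fixing a
variable at a real value. It is then also preserved by
$\partial_x+\partial_y$, as one sees by substituting $(x+u,y+u)$ and
differentiating at $u=0$.

Let $r(x,y)=r_0(y)+xr_1(y)$ be stable with nonnegative coefficients, and set
$\alpha=r_1(0)$ and $\beta=r_0'(0)$. We claim that
\begin{equation}\label{eq:onestep}
 \inf_{x>0}\frac{r(x,\lambda x)}x\le e^\lambda(\alpha+\beta)
 =e^\lambda(\partial_x+\partial_y)r(0,0).
\end{equation}
If $r_0(0)=0$, this follows by letting $x\downarrow0$. Otherwise we may
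assume $r_0(0)=1$. Stability forces $\mathrm{Im}(r_1(y)/r_0(y))\le0$ for $y$
near zero in the upper half plane, so $r_1'(0)\le\alpha\beta$. Thus
$\partial_y\log r(x,0)\le\beta$ for all $x>0$. The polynomial $r(x,\cdot)$
has only negative real roots and is therefore log-concave on $[0,\infty)$.
It follows that $r(x,\lambda x)\le(1+\alpha x)e^{\lambda\beta x}$. Choosing
$x=1/\beta$, or letting $x\to\infty$ if $\beta=0$, proves \eqref{eq:onestep}.

Now define
$$
 p_d(x,y)=\det\bigg(\sum_{i=1}^d(x_iY^*E_iY+y_it^2\Sigma_i)\bigg),\qquad
 p_{j-1}=(\partial_{x_j}+\partial_{y_j})p_j\big|_{x_j=y_j=0}.
$$
Each $p_j$ is stable with nonnegative coefficients. It is affine in each
$x_i$, since $Y^*E_iY$ has rank at most one. Applying \eqref{eq:onestep}
successively to $p_1,\ldots,p_d$ gives
$$
 p_0\ge e^{-\lambda d}\inf_{x>0}\frac{p_d(x,\lambda x)}{x_1\cdots x_d}
 =e^{-\lambda d}\,e^{dF(Y,\lambda t^2\Sigma)}.
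$$

Finally, $p_0$ is the coefficient of $x_1\cdots x_d$ in
$\det(\sum_ix_iB_i)$ for $B_i=Y^*E_iY+t^2\Sigma_i$. This coefficient is
multilinear in $B_1,\ldots,B_d$. Each $B_i$ is the mean of
$(Y+tH)^*E_i(Y+tH)$, and these matrices are independent. For them the
coefficient equals $|\det(Y+tH)|^2$. Hence $p_0=\EE|\det(Y+tH)|^2$.
\end{proof}

\subsection{From second moments to logarithms}

We next move the logarithm inside the expectation, working one row at a time
as in \cite{Bar99}. The loss is small because the noise on the left-hand
side is weaker than on the right.

\begin{lem}\label{lem:rows}
For $Y\in\M_d(\CC)$ and $t,\eps>0$,
$$
 \log\EE|\det(Y+\eps tH)|^2\le\EE\log|\det(Y+tH)|^2+2\eps d.
$$
\end{lem}

\begin{proof}
Let $H'$ be an independent copy of $H$, let $\EE'$ denote expectation with
respect to $H'$, and set
$$
 Z_i=\EE'\big|\det\big(Y+tH+\eps t(E_1+\cdots+E_i)H'\big)\big|^2.
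$$
By \eqref{eq:psh}, the left-hand side in the lemma is at most $\EE\log Z_d$.
It thus suffices to show that $\EE\log Z_i\le\EE\log Z_{i-1}+2\eps$.

Condition on all rows of $H$ except the $i$th, and let
$\zeta=(\zeta_{ik})_{k\le n}$. The determinant is affine in each row. There
are thus a vector $b$ in the Hilbert space of square integrable functions of
$H'$, and a linear map $B$ from $\CC^n$ to that space, such that
$$
 Z_{i-1}=\|b+B\zeta\|^2,\qquad Z_i=\|b+B\zeta\|^2+\eps^2\|B\|_\HS^2.
$$
We may assume $B\ne0$. Since $\log(1+u^2)\le u$ for $u\ge0$, we have
$\log Z_i\le\log Z_{i-1}+\eps\|B\|_\HS/\|b+B\zeta\|$. Averaging over $\zeta$,
$$
 \EE_\zeta\frac{\|B\|_\HS}{\|b+B\zeta\|}\le
 \EE_\zeta\frac{\|B\|_\HS}{\|B\zeta\|}\le\EE\frac1{|\zeta_{i1}|}=\sqrt\pi<2.
$$
The first step is Anderson's inequality. The second uses the singular value
decomposition of $B$ and the convexity of $u\mapsto u^{-1/2}$.
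\end{proof}

\subsection{Removing the auxiliary noise}

The last lemma is the only place where the definition of $\kappa$ is used.

\begin{lem}\label{lem:remove}
For $\eps>0$ we have
$\EE\log\Delta(X+\eps\kappa^{-1/2}H)\le\EE\log\Delta(X)+\eps$.
\end{lem}

\begin{proof}
Let $\zeta$ be a standard complex Gaussian vector in $\CC^n$, independent of
$g$. For every matrix $M$,
$$
 \Var(\tr HM)=\sum_i\Var((XM)_{ii})\le\kappa\Var(\tr XM)
 =\kappa\Var(\tr A(\zeta)M).
$$
Hence $A(\zeta)$ has the law of $\kappa^{-1/2}H$ plus an independent
circularly symmetric Gaussian matrix. By \eqref{eq:psh}, it suffices to show
that the polynomial $p(x)=\det(A_0+A(x))$ satisfies
\begin{equation}\label{eq:trig}
 \EE\log|p(g+\eps\zeta)|\le\EE\log|p(g)|+\eps d.
\end{equation}

Let $g'$ be an independent copy of $g$. As $p$ has degree at most $d$,
$$
 q(w)=w^d\,p\Big(\frac{w+w^{-1}}2\,g+\frac{w-w^{-1}}{2i}\,g'\Big)
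$$
is a polynomial in $w$. For $|w|=e^{-t}$, the argument of $p$ has the law of
$g\cosh t+ig'\sinh t$, by rotation invariance of $(g,g')$. The mean of
$\log|q|$ over a circle centered at zero increases with the radius. Taking
expectations, we obtain for $t\ge0$
$$
 -td+\EE\log|p(g\cosh t+ig'\sinh t)|\le\EE\log|p(g)|.
$$
If $\sinh t=\eps/\sqrt2$, then $t\le\eps$ and $g\cosh t+ig'\sinh t$ has the
law of $g+\eps\zeta$. This proves \eqref{eq:trig}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:quenched} and Theorem
\ref{thm:main}}

Let $t=\eps\kappa^{-1/2}$. We apply Lemma~\ref{lem:remove}, and then
Lemmas~\ref{lem:rows} and~\ref{lem:vdw} conditionally on $X$ with
$\lambda=\eps$. This gives
\begin{align*}
 2\,\EE\log\Delta(X)&\ge\tfrac1d\,\EE\log|\det(X+tH)|^2-2\eps\\
 &\ge\tfrac1d\,\EE\log\EE\big[|\det(X+\eps tH)|^2\,\big|\,X\big]-4\eps\\
 &\ge\EE F(X,\eps^3t^2\Sigma)-5\eps,
\end{align*}
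which is Proposition~\ref{prop:quenched}.

Now let $\eps\le\frac12$ and $\xi=\log\Delta(X)-\log\Delta(\Xf)$. Apply
Theorem~\ref{thm:cap} with $a=2\kappa\eps^{-5}$, for which
$\log a\le6\log(\kappa/\eps)$. We obtain
$$
 -\EE\xi\le C\eps+C\,\frac{\log(\kappa/\eps)}{\log(1/v)}\,\omega.
$$
Since $\EE|\xi|=2\,\EE\xi_+-\EE\xi$, this and \eqref{eq:upper} prove
\eqref{eq:twosided}. \qed

\section{Applications and counterexamples: proofs}\label{sec:rest}

\subsection{Proof of Theorem \ref{thm:elliptic}}\label{sec:pfelliptic}

The assumptions state that $\sum_kA_kA_k^*=\sum_kA_k^*A_k=\id$ and
$\sum_kA_k^2=\varrho\id$. Every $*$-moment of $\Xf$ is a sum over noncrossing
pairings \cite{NS06}. Each pairing can be evaluated by removing adjacent
pairs one at a time, and every removal produces a scalar. Thus $\Xf$ has the
same $*$-distribution as the elliptic element
$$
 x=\sqrt{\tfrac{1+\varrho}2}\,s_1+i\sqrt{\tfrac{1-\varrho}2}\,s_2,
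$$
whose Brown measure is $\nu_\varrho$ \cite{BL01}.

Apply Lemma~\ref{lem:dyson} with $d=1$ to $Y=(x-z)/t$. Here
$\alpha=\beta=t^2\tau[(t^2+|x-z|^2)^{-1}]$, and the lemma states that
$\alpha\le t$. Therefore
$$
 \frac d{dt}\,\tau\big[\log(t^2+|x-z|^2)\big]=\frac{2\alpha}t\le2.
$$
For $|z|\le r$, Theorem~\ref{thm:main} thus applies to $(X-z)/(1+r)$ with
$\omega\le(3+2r)\eta$. Choosing $\eps=\eta/2$ gives
$$
 \EE|\log\Delta(X-z)-\log\Delta(\Xf-z)|\le C_r\,\eta\,(1+\log\kappa(X)),
$$
and we conclude by \eqref{eq:girko}. \qed

\subsection{Proof of Theorem \ref{thm:counter}}

We regard $X$ as a weighted directed graph. It consists of a long chain that
is closed into a cycle by links whose contributions cancel.

Take disjoint sets $V_1,\ldots,V_K$ of size $N$. For $t<K$, fill the block
$V_t\times V_{t+1}$ with independent $N(0,\frac1N)$ variables. Match each
$u\in V_K$ with a distinct $w\in V_1$. For each matched pair, add two new
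sets $U,U'$ of size $N$ and set
$$
 \begin{bmatrix}X_{uw}&X_{uU}&X_{uU'}\\X_{Uw}&X_{UU}&X_{UU'}\\
 X_{U'w}&X_{U'U}&X_{U'U'}\end{bmatrix}=
 \begin{bmatrix}0&x^T&y^T\\y&B&0\\-x&0&B^T\end{bmatrix}.
$$
Here $x,y\in\RR^N$ have $N(0,\frac1{2N})$ entries. The matrix $B$ has zero
diagonal and centered Gaussian off-diagonal entries of variance
$(1-\frac1{2N})/(N-1)$. All these variables are independent, with fresh
copies for each pair. All other entries of $X$ vanish. The dimension is
$KN+2N^2$.

Each variable appears in at most two entries, which lie in different rows
and different columns. Thus $\EE XX^*$ and $\EE X^*X$ are diagonal. They
equal $\id$, as the variances in every row and column sum to one. The row
indices at which a given variable appears are distinct from its column
indices, so $A_k^2=0$ for all $k$ and $\EE X^2=0$. The matrices $A_k$ have
disjoint supports, so $v(X)^2=\max_k\|A_k\|_\HS^2\le\frac3N$.

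Now compute $\det(z-X)$ for large $z$ by taking the Schur complement with
respect to all the sets $U,U'$. The only entries that can change are those
in the positions $(u,w)$, and up to sign they change by
$$
 x^T(z-B)^{-1}y-y^T(z-B^T)^{-1}x=0.
$$
What remains is $z$ minus a strictly upper triangular matrix of size $KN$.
Hence $\det(z-X)=z^{KN}\prod\det(z-B)^2$, where the product is over the
matched pairs. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}

Let $Y_0$ and $Y_1$ be independent $3\times3$ matrices with zero diagonal,
whose other entries are circularly symmetric Gaussians of variance $\frac12$.
We take $Y_0$ to be skew-symmetric with independent entries above the
diagonal, and $Y_1$ to have independent entries. Set
$$
 Y=(1-\kappa^{-1})^{\frac12}Y_0+\kappa^{-\frac12}Y_1.
$$
Then $v(Y)\le1$. Also
$\sum_i\Var((YM)_{ii})=\Var(\tr Y_1M)\le\kappa\Var(\tr YM)$, so
$\kappa(Y)\le\kappa$. As in section~\ref{sec:pfelliptic}, $Y_{\rm free}$ is a
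circular element, and so $\log\Delta(Y_{\rm free})=-\frac12$. On the other
hand, $\det Y_0=0$ implies that $\EE|\det Y|^2\le C/\kappa$.

Let $K=\lceil\log(1/v)\rceil$. Let $X$ be the $K\times K$ block matrix with
$3\times3$ identity blocks on the superdiagonal, $vY$ in the lower left
corner, and zeros elsewhere. Then $\|X\|_2\le1$, $v(X)\le v$ and
$\kappa(X)\le\kappa$. Moreover,
$$
 X^K=\id_K\otimes vY,\qquad\quad\Xf^K=\id_K\otimes vY_{\rm free}.
$$
Thus $|\log\Delta(\Xf)|=(\log(1/v)+\frac12)/K\le2$ and
$$
 \EE|\log\Delta(X)-\log\Delta(\Xf)|=\frac{\EE|\log\Delta(Y)+\frac12|}K
 \ge\frac{\log\kappa-C}{6K}.
$$
This proves the first claim when $\kappa$ exceeds a universal constant. For
smaller $\kappa$ we use the example with $\kappa=1$, for which
$\EE|\log\Delta(Y)+\frac12|$ is a positive constant.

Finally, let $\kappa=v^{-\delta}$ and $v\to0$, so that $v^{1/K}\to e^{-1}$.
By the spectral mapping theorem for Brown measures \cite{Bro86},
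$\mu_{\Xf}\{|z|\le r\}=\min\{1,r^{2K}/v^2\}$. Hence $\mu_{\Xf}$ concentrates
on $|z|=e^{-1}$. By Markov's inequality, $\Delta(Y)\le\kappa^{-1/7}$ with
probability $1-o(1)$, and then $Y$ has an eigenvalue of modulus at most
$\kappa^{-1/7}$. It gives rise to $K$ of the $3K$ eigenvalues of $X$, all of
modulus at most $(v\kappa^{-1/7})^{1/K}=e^{-1-\delta/7}+o(1)$. \qed

\end{document}
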